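\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Recognizing the Planar Graphs that Need Four Pages is Hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is NP-complete to decide whether a planar graph has a book embedding in three pages, even for graphs of bounded degree.
\end{abstract}

\section{Introduction}

In a {\em book embedding}, the nodes of a graph are arranged along a line and every edge is assigned to a ``page'', in such a way that the edges of each page can be drawn on one side of the line without crossings. The {\em pagenumber} of the graph is the least number of pages for which this is possible. The notion goes back to Ollmann \cite{Oll} and to Bernhart and Kainen \cite{BK}; see \cite{CLR} for its uses in VLSI design and in sorting with stacks.

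One page suffices precisely for the outerplanar graphs, and two pages for the subgraphs of Hamiltonian planar graphs \cite{BK}. The first class can be recognized in linear time. Recognizing the second is NP-complete \cite{W,CLR}, and its complexity is now known quite precisely \cite{GMOPR}. At the other end, Yannakakis \cite{Ya1} showed how to embed any planar graph in four pages in linear time. That three pages do not always suffice was proved in 2020 by Yannakakis \cite{Ya2} and, independently, by Bekos, Kaufmann, Klute, Pupyrev, Raftopoulou and Ueckerdt \cite{BKKPRU}, who also verified by computer an example with 275 nodes.

These examples show that the planar graphs with a 3-page embedding form a proper subclass of the planar graphs. They leave open whether the subclass has a simple description, such as a finite list of forbidden subgraphs or a polynomial-time test, and to our knowledge this has remained open. We show that it has no such description. Deciding whether a planar graph has pagenumber three or four is NP-complete, even if the degree is bounded by a fixed constant (Theorem \ref{thm:main}). This determines the complexity of $k$-page embedding of planar graphs for the last remaining value of $k$. We also prove, with no complexity assumption, that for every $m$ there is a planar graph of bounded degree that needs four pages although all its subgraphs with at most $m$ nodes fit in three (Theorem \ref{thm:local}).

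We comment briefly on the method. A reduction needs gadgets that restrict 3-page embeddings severely, but that can themselves be embedded. We obtain them from the mere existence of a planar graph that needs four pages; nothing about its structure is used. Subdividing the edges of such a graph one by one gives a graph $Z$ that is only just embeddable. From many copies of $Z$ we build a planar gadget $Q$ that forces all the other edges at a chosen node onto a single page. The three pages can then play the role of three vertex colors. One difficulty remains: a 3-coloring of a planar graph does not by itself tell us how to order the nodes. We show that it does when two of the color classes induce a forest, and we give a reduction from satisfiability that produces colorings of this kind.

Several ingredients come from earlier work. Two ideas are taken from \cite{Ya2}: to force the edges at two nodes to use all three pages, and to trap nodes behind three paths on different pages. The passage to copies of a gadget that are all embedded alike follows the ``majority'' and ``monotonic'' properties of \cite{BKKPRU}. Extracting a gadget from a critical example is an old device; see the signal senders of \cite{BEL} or the conditional reduction in \cite{DMP}. Graphs with the colorings that we use are known as near-bipartite \cite{BDFJP}, and the diamonds and triangles in Lemma \ref{lem:sat} are standard in reductions to 3-coloring \cite{GJS}.

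The method has limits. Our degree bound comes from Ramsey's theorem and is very large, and our graphs are not triangulations. None of them can be embedded in two pages, so we do not decide whether it is NP-hard to distinguish pagenumber two from pagenumber four. Finally, the node order in our embeddings depends on the satisfying assignment, so nothing follows about 3-page embedding with a prescribed order \cite{BRS}.

Section 2 fixes the terminology and describes how many copies of a graph can be embedded together. Section 3 builds the gadget $Q$. Section 4 gives the reduction and the two theorems.

\section{Preliminaries}

We place the nodes on a circle, draw the edges as chords, and refer to the pages as {\em colors} 1, 2, 3. Two edges {\em conflict} if they have four distinct ends that alternate around the circle. From now on, an {\em embedding} is a cyclic order of the nodes together with a 3-coloring of the edges in which conflicting edges have different colors. Cutting the circle gives an embedding on a line. An {\em interval} is a set of consecutive nodes. An edge with both ends in a given interval, arc or line {\em covers} the nodes that lie strictly between its ends there.

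To {\em attach} a graph $H$ to an edge of a graph $G$ is to identify a specified edge of $H$, its {\em base}, with that edge; the two graphs are otherwise disjoint. If $G$ and $H$ are planar, so is the result.

We use three published results: some planar graph has no embedding \cite{Ya2,BKKPRU}; every planar graph has pagenumber at most four \cite{Ya1}; and every bipartite planar graph has pagenumber at most two \cite{FMP}. The source of the reduction is planar 3-SAT \cite{L}.

\begin{proposition}\label{prop:path}
If a path avoids $x$ and $y$ and joins two nodes on different sides of the chord $(x,y)$, then some edge of the path conflicts with $(x,y)$.
\end{proposition}
\begin{proof}
Some two consecutive nodes of the path are on different sides.
\end{proof}

Let $H$ be a graph with two specified nonadjacent nodes $u,v$, its {\em poles}; the other nodes are {\em inner}. Take copies $H_1,H_2,\ldots$ of $H$ that share the poles and nothing else, and write $x_i$ for the copy of $x$ in $H_i$. Given an embedding of their union, order the nodes linearly starting from $u$. A set of copies is {\em uniform} if corresponding edges have the same color and, for all inner nodes $x,y$,
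\begin{itemize}
\item whether $x_i$ precedes $v$ does not depend on $i$, and
\item whether $x_i$ precedes $y_j$ depends only on which of $i<j$, $i=j$, $i>j$ holds.
\end{itemize}
Label each pair $i<j$ with the embedding induced on $H_i\cup H_j$. There are finitely many labels, so by Ramsey's theorem there is a number $N(H)$ such that every embedding of $N(H)$ copies contains four uniform copies. We renumber these $1,\ldots,4$, keeping their relative order.

\begin{proposition}\label{prop:blocks}
Consider the embedding induced on four uniform copies of $H$. The inner nodes of $H$ can be partitioned into {\em blocks} with the following properties.\\
(1) The copies $X_1,\ldots,X_4$ of a block $X$ are intervals, and they follow one another directly, in this order or in the reverse order.\\
(2) Define the {\em target} of an edge leaving $X$ to be the pole or the block that contains its other end. Edges that leave $X$ and have different targets have different colors.
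\end{proposition}
\begin{proof}
(1) For every inner node $x$, the sequence $x_1,\ldots,x_4$ is monotone and lies on one side of $v$. Let $x\neq y$, and suppose that the sequence of $x$ is increasing; the other case is symmetric. There are four possibilities for the comparisons between $x_i$ and $y_j$ with $i\ne j$.

If $x_i<y_j$ for all $i\neq j$, then also $x_1<x_2<y_1$, so all copies of $x$ precede all copies of $y$. Likewise, if $x_i>y_j$ for all $i\ne j$, then all copies of $y$ precede all copies of $x$. If $x_i<y_j$ exactly when $i>j$, then $x_3<y_2<x_1$, which is impossible. If $x_i<y_j$ exactly when $i<j$, then $y_1<x_2<y_3$. Hence the sequence of $y$ is increasing too, and both of $x_i,y_i$ precede both of $x_j,y_j$ whenever $i<j$. In this last case we call $x$ and $y$ {\em interlaced}.

If $y$ is interlaced with both $x$ and $z$, then $y_2$ lies between $x_1$ and $x_3$ and also between $z_1$ and $z_3$, so $x$ and $z$ are interlaced or equal. Thus being interlaced or equal is an equivalence relation. Its classes satisfy (1).

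(2) Let $(x,p)$ and $(y,q)$ be edges with $x,y\in X$ and different targets. The copies of $X$ and of the two targets occupy three disjoint arcs. Therefore, either the first copy of $(x,p)$ conflicts with the second copy of $(y,q)$, or the second copy of $(x,p)$ conflicts with the first copy of $(y,q)$.
\end{proof}

\section{The Gadgets}

All our gadgets are made from one fixed graph $Z$. We write $Z+ab$ for $Z$ with the edge $(a,b)$ added.

\begin{lemma}\label{lem:Z}
There is a connected graph $Z$ with nonadjacent nodes $a,b$ such that $Z+ab$ is planar and has no embedding, and the following hold.\\
(1) In any embedding of a graph containing $Z$, if a node $r$ outside $Z$ is adjacent to $a$ and $b$, then $(r,a)$ and $(r,b)$ have different colors.\\
(2) $Z$ has an embedding on a line in which no edge of color 2 covers $a$ and no edge of color 3 covers $b$.
\end{lemma}
\begin{proof}
Take a planar graph with no embedding and subdivide each of its edges once, one edge at a time. The final graph is bipartite and planar, so it has an embedding. Let $G'$ be the last graph in the sequence with no embedding, let $(a,b)$ be the edge subdivided next, and let $G''$ be the resulting graph. Components can be embedded separately, so the component of $G'$ containing $(a,b)$ has no embedding. Let $Z$ be this component without the edge $(a,b)$. It has an embedding, being a subgraph of $G''$. If $Z$ were disconnected, we could embed its two components side by side with $a$ next to $b$, and then add $(a,b)$. Hence $Z$ is connected.

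(1) Suppose that $(r,a)$ and $(r,b)$ have the same color. By Proposition \ref{prop:path}, no edge of $Z$ of this color conflicts with the chord $(a,b)$. This gives an embedding of $Z+ab$, a contradiction.

(2) Take an embedding of $G''$ and let $r$ be the node subdividing $(a,b)$. By (1), we may name the colors so that $(r,a)$ has color 2 and $(r,b)$ has color 3. Cut the circle at $r$ and keep only $Z$.
\end{proof}

We call the embedding in (2) the {\em standard layout} of $Z$.

The gadget $Q_1$ consists of $Z$, two more nodes $t,v$, and the edges
\[
(t,v),\quad (t,a),\quad (t,b),\quad (v,a),\quad (v,b).
\]
Its base is $(t,v)$, and $v$ is its {\em head}. It is planar, since it is obtained by attaching $Z+ab$ to an edge of $K_4$ and deleting that edge. A {\em cell} with poles $u,v$ consists of $Q_1$, a new node $u$, and the edge $(u,t)$. We call $t$ the {\em terminal} of the cell.

\begin{lemma}\label{lem:cell}
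Let $H$ be a graph with poles $u,v$ that contains a cell with the same poles, and whose inner nodes induce a connected graph. In every embedding of $N(H)$ copies of $H$ there are four copies such that\\
(1) their inner nodes lie in four disjoint subarcs of one arc between $u$ and $v$, in the order of their indices or in the reverse order, and\\
(2) some color is used by all their edges at $u$ and by none of their edges at $v$.
\end{lemma}
\begin{proof}
Take four uniform copies, and let $X$ be the block containing the terminal $t$. Both poles are targets of $X$. By Lemma \ref{lem:Z}(1), the edges at $v$ use at least two colors. So if $X$ is the only block, then (1) and (2) follow from Proposition \ref{prop:blocks}.

Suppose that there are other blocks. By connectivity, some block $Y$ is a target of $X$. As there are only three colors, $X$ has exactly three targets and uses one color for each. Say that its edges to $u$, $v$ and $Y$ have colors 1, 2 and 3, respectively.

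The nodes $a,b$ are not both in $X$, because $(v,a)$ and $(v,b)$ have different colors. They are not both outside $X$, because $(t,a)$ and $(t,b)$ have different colors. The rest of the argument is symmetric in $a$ and $b$, so assume that $a\in X$ and $b\in Y$. The edge $(v,a)$ has color 2, so $(v,b)$ does not. Nor does $(v,b)$ have color 3, which is the color of the edges from $Y$ to $X$. Hence $(v,b)$ has color 1, and all edges from $Y$ to blocks other than $X$ have color 2.

Now keep only the first copy of $Z$, and let $X$ and $Y$ denote the intervals formed by its nodes in these two blocks. We have shown the following; the last two facts come from the colors of $(v,a)$ and $(v,b)$.
\begin{itemize}
\item Every edge leaving $X$ goes to $Y$ and has color 3.
\item Every other edge leaving $Y$ has color 2.
\item No edge inside $X$ that covers $a$ has color 2.
\item No edge inside $Y$ that covers $b$ has color 1.
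\end{itemize}
Move $X$ around the circle, without changing its internal order, so that it immediately precedes $Y$. Then interchange the colors 1 and 2 on the edges inside $X$.

The result is again an embedding of $Z$. The interchange is harmless, because an edge inside $X$ conflicts only with edges inside $X$ and with edges of color 3. The move preserves the cyclic order of the nodes outside $X$, and also that of the nodes in $X\cup Y$. Since $X\cup Y$ is now an interval, any new conflict is between an edge from $X$ to $Y$ and an edge from $Y$ to the outside of $X\cup Y$. These have colors 3 and 2.

In the new embedding, an edge that conflicts with the chord $(a,b)$ lies inside $X$ and covers $a$, or lies inside $Y$ and covers $b$, or leaves $Y$. None of these edges has color 1. Thus we can add $(a,b)$ with color 1, contrary to the choice of $Z$.
\end{proof}

Our second gadget $Q_2$ has poles $A,v$. It consists of a {\em main cell} with poles $A,v$ and terminal $t$, together with $N(C)$ {\em secondary cells} with poles $t,v$, where $C$ denotes the cell. Here $A$ plays the role of $u$ in the main cell, and $t$ plays it in the secondary cells. We call $t$ the terminal of $Q_2$. It is the only neighbor of $A$, and $Q_2-A$ is a planar graph containing the edge $(t,v)$.

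A {\em chain} consists of $n=N(Q_2)$ copies of $Q_2$ with common poles $A,v$, together with a path $t_1,\ldots,t_n$ through their terminals.

Chains produce obstacles of the following kind. Fix an embedding of a graph in which $A$ and $v$ are nonadjacent, and order each of the two arcs between them from $A$ to $v$. A neighbor $t$ of $A$ is a {\em gate} of color $i$ if there is an edge $(t,s)$, with $s$ in the same arc as $t$ and not adjacent to $A$, such that
\begin{itemize}
\item $(A,t)$ and $(t,s)$ have color $i$, and
\item for each color $j\neq i$, the node $v$ has an edge of color $j$ to a node covered by $(t,s)$, and an edge of color $j$ to a node of this arc that precedes both $t$ and $s$.
\end{itemize}

\begin{lemma}\label{lem:gates}
In any embedding of a graph that contains a chain as an induced subgraph, there are $i<j<k$ such that $t_i,t_j,t_k$ are gates in the same arc, and $t_j$ lies between $t_i$ and $t_k$.
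\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:cell} to the copies of $Q_2$. We obtain four copies in disjoint subarcs of one arc. Say that their edges at $A$ have color 1. Then their edges at $v$ have colors 2 and 3, and each copy uses both. It suffices to show that the terminals of the three copies other than the one nearest to $A$ are gates.

Let $t$ be one of these terminals, and let $I$ be the subarc containing its copy. Apply Lemma \ref{lem:cell} to the secondary cells of this copy. It gives two cells that lie in disjoint subarcs of one arc between $t$ and $v$. They lie in $I$, and $v$ does not, so they are on the same side of $t$ in $I$. Let $s$ be the terminal of the cell that is farther from $t$. The edge $(t,s)$ covers the nodes $a,b$ of the nearer cell, whose edges to $v$ have the two colors 2 and 3. Hence $(t,s)$ has color 1. The copy of $Q_2$ nearest to $A$ supplies the required edges from $v$ to nodes preceding $t$ and $s$.
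\end{proof}

\begin{lemma}\label{lem:trap}
Let $t,t'$ be two gates in the same arc, and let $P$ be a path that consists of neighbors of $A$ and avoids $t$ and $t'$. If some node of $P$ lies between $t$ and $t'$, then all edges from $A$ to $P$ have the same color.
\end{lemma}
\begin{proof}
Assume that $t$ precedes $t'$ and has color $i$. Let $(t,s)$ and $(t',s')$ be the edges in the definition of a gate, and let $K$ and $K'$ be the closed subarcs that they span. An edge from $A$ to a node in $K$, or to a later node of the arc, conflicts with edges at $v$ of both colors other than $i$. So it has color $i$. In particular, the gate $t'$ has color $i$, and it suffices to show that all of $P$ lies between $t$ and $t'$.

No neighbor of $A$ is covered by $(t,s)$, since its edge to $A$ would have color $i$ and conflict with $(t,s)$. The same holds for $(t',s')$. Also, $s$ and $s'$ are not adjacent to $A$. Hence $P$ avoids $K\cup K'$.

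Suppose that an edge $(q,q')$ of $P$ has exactly one end between $t$ and $t'$. Then $K$ and $K'$ are on different sides of this edge. They are joined by the path $t,A,t'$ of color $i$ and, for each $j\neq i$, by a path of length two and color $j$ through $v$. These three paths avoid $q$ and $q'$. By Proposition \ref{prop:path}, no color is available for $(q,q')$.
\end{proof}

We can now define the main gadget. To put a {\em cap} on an end terminal of a chain, add a new node $z$ adjacent to this terminal and to $A$, and attach $Q_1$ to the edge $(z,A)$ with head $A$. The gadget $Q$ consists of three chains $P_0,P_1,P_2$ with the same poles $A,v$, and of the following additions:
\begin{itemize}
\item a cap on each end of $P_0$;
\item a cap on the first terminal of $P_1$;
\item a node $x$ adjacent to $A$ and to the last terminal of $P_1$.
\end{itemize}
The base of $Q$ is $(A,x)$. To see that $Q$ is planar, draw the three paths of terminals, extended by the nodes $z$ and $x$, along a horizontal line, with $A$ above it and $v$ below it. The rest of $Q$ is obtained by attaching planar graphs to edges of this drawing.

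\begin{lemma}\label{lem:force}
Let $(A,x)$ be an edge of a graph $G$ in which the neighbors of $A$ induce a connected subgraph. Attach $Q$ to $(A,x)$. In every embedding of the resulting graph, all edges of $G$ at $A$ have the same color.
\end{lemma}
\begin{proof}
Choose three gates for each chain by Lemma \ref{lem:gates}, and say that the chain {\em lives} in the arc containing them.

Suppose that a chain with gates $t_i,t_j,t_k$ lives in the same arc as another chain, and let $g$ be a gate of the latter in this arc. Then $t_j$ lies between $g$ and $t_i$, or between $g$ and $t_k$. In the first case the path $t_j,t_{j+1},\ldots,t_n$ avoids these two gates, and in the second case the path $t_j,t_{j-1},\ldots,t_1$ does. Call the end of the chain reached by this path {\em trapped}. By Lemma \ref{lem:trap}, if we extend the path beyond the trapped end through neighbors of $A$ outside the chains, then all edges from $A$ to the extended path have the color of $(A,t_j)$.

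A trapped end has no cap. Otherwise the path could be extended through $z$ to either of the nodes $a,b$ of the cap. Then $(A,a)$ and $(A,b)$ would have the same color, contrary to Lemma \ref{lem:Z}(1).

It follows that no other chain lives in the arc of $P_0$. Therefore $P_1$ and $P_2$ live in the same arc, and the last end of $P_1$ is trapped. From there the path can be extended through $x$ to every neighbor of $A$ in $G$.
\end{proof}

The gadget imposes essentially no other restriction.

\begin{lemma}\label{lem:insert}
Suppose that $G$ has an embedding in which all edges at $A$ have the same color and a neighbor $x$ of $A$ is next to $A$ on the circle. Attach $Q$ to $(A,x)$. The embedding extends to the resulting graph, with all new nodes placed in the two gaps next to $A$.
\end{lemma}
\begin{proof}
Assume that the edges at $A$ have color 1. Let $L$ be the sequence of the other nodes of $G$ around the circle, starting with $x$. We first lay out the parts of $Q$ on a line, with $A$ to the left and $v$ to the right.

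{\em Chains.} Lay out a cell with poles $u,v$ as its terminal $t$ followed by the standard layout of $Z$. Give color 1 to $(u,t)$, color 2 to $(t,v),(t,a),(v,a)$, and color 3 to $(t,b),(v,b)$. Lay out $Q_2$ as its main cell followed by its secondary cells. Lay out a chain as its copies of $Q_2$ in order, and give color 1 to the edges $(t_i,t_{i+1})$.

This is an embedding of the chain. The only edges of color 2 that leave a copy of $Z$ start at $a$, which is not covered by an edge of color 2 of this copy. The edge $(t,a)$ covers only nodes of this copy other than $a$. The remaining edges of color 2 share the end $v$. The same argument applies to color 3 and $b$. No edge of color 1 leaves a copy of $Z$. The remaining edges of color 1 either end at $A$ or run to the right from some $t_i$, and the latter cover none of $t_1,\ldots,t_n$.

{\em Caps.} Lay out a cap as the mirror image of the layout of a cell, with $A$ as the head and with colors 1 and 2 interchanged. Thus its copy of $Z$ is followed by $z$. The edges $(A,z),(A,a),(z,a)$ have color 1, and $(A,b),(z,b)$ have color 3.

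{\em Assembly.} Let $D_0$ and $D_0'$ be the caps on the first and last terminals of $P_0$, and let $D_1$ be the cap of $P_1$. Fill the two arcs from $A$ to $v$ as follows:
\[
\begin{array}{ll}
\text{first arc:} & A,\ D_0',\ D_1,\ P_1,\ L,\ P_2,\ v;\\[2pt]
\text{second arc:} & A,\ D_0,\ P_0,\ v, \quad\text{with colors 1 and 2 interchanged.}
\end{array}
\]
The edges of $G$ keep their colors, and its nodes keep their cyclic order.

Edges belonging to different arcs do not conflict. An edge from one piece to a pole does not conflict with an edge inside another piece. In the first arc, the edges at $v$ have colors 2 and 3. The edges at $A$ have color 1, except for the edges $(A,b)$ of the caps, and the caps precede all neighbors of $v$. So an edge at $A$ and an edge at $v$ of the same color do not conflict. The second arc is similar.

Four edges remain. The edges from $D_0$ to $P_0$ and from $D_1$ to $P_1$ join consecutive nodes and can have any color. The edge from the last terminal of $P_1$ to $x$ gets color 1. Since $x$ is the first node of $L$, it behaves just like an edge $(t_i,t_{i+1})$. Finally, the edge from the last terminal of $P_0$ to the node $z$ of $D_0'$ gets color 2. It conflicts only with edges at $A$ in the first arc and with edges at $v$ in the second arc, and all of these have colors 1 and 3.
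\end{proof}

\section{The Graph}

Let $\Gamma$ be a connected plane graph with at least one edge. We construct from it a planar graph $G(\Gamma)$. To keep the two graphs apart, we speak of the {\em vertices} of $\Gamma$ and the {\em nodes} of $G(\Gamma)$.

Let $w$ be a vertex, with incident edges $e_1,\ldots,e_d$ in clockwise order. Take a polygon $A_1,\ldots,A_{d+1}$ and triangulate it in zigzag fashion, so that its degrees are at most 4; for $d=1$ take a single edge. For $i=1,\ldots,d$, add a node $x_i$ adjacent to $A_i$ and $A_{i+1}$. The result is a triangulated polygon $T_w$ with boundary
\[
A_1,x_1,A_2,x_2,\ldots,A_d,x_d,A_{d+1}.
\]
We write $A(w,e_i)=A_i$ and $x(w,e_i)=x_i$.

For each edge $e=(w,w')$ of $\Gamma$, add a path $q_1,q_2,q_3$ of new nodes. Join all three to both $A(w,e)$ and $A(w',e)$. Also join $q_1$ to $x(w,e)$ and $q_3$ to $x(w',e)$. Call the resulting graph $G_0$.

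The graph $G_0$ is planar. Draw each $T_w$ in a small disk around $w$ with its boundary running clockwise, and draw the three paths from $A(w,e)$ to $A(w',e)$ along $e$. The nodes $x(w,e)$ and $x(w',e)$ lie on opposite sides of these paths, so they can be joined to $q_1$ and $q_3$.

The graph $G(\Gamma)$ is obtained from $G_0$ by attaching a copy of $Q$ to every edge $(A(w,e),x(w,e))$, with $A(w,e)$ in the role of $A$. It is planar and its size is linear in that of $\Gamma$. Its maximum degree is at most a constant $\Delta$ that does not depend on $\Gamma$.

\begin{lemma}\label{lem:sound}
If $G(\Gamma)$ has an embedding, then $\Gamma$ is 3-colorable.
\end{lemma}
\begin{proof}
The neighbors of $A(w,e)$ in $T_w$ form a path, and its three other neighbors in $G_0$ are connected to this path through $x(w,e)$. By Lemma \ref{lem:force}, all edges of $G_0$ at $A(w,e)$ have one color. Since $A_1,\ldots,A_d$ is a path in $T_w$, this color depends only on $w$; call it $\chi(w)$.

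Let $e=(w,w')$ be an edge. Two of its nodes $q_1,q_2,q_3$ lie in the same arc between $A(w,e)$ and $A(w',e)$. Hence an edge from $A(w,e)$ to one of them conflicts with the edge from $A(w',e)$ to the other, and $\chi(w)\neq\chi(w')$.
\end{proof}

For the opposite direction we need a stronger hypothesis. A proper 3-coloring of $\Gamma$ is {\em good} if the vertices of colors 1 and 2 induce a forest.

\begin{lemma}\label{lem:order}
Given a good coloring of $\Gamma$, the edges of $\Gamma$ can be ordered cyclically so that\\
(1) the edges at each vertex appear in their clockwise order around it or in the reverse order, and\\
(2) if two distinct vertices have the same color, then no two edges at the first alternate with two edges at the second.
\end{lemma}
\begin{proof}
Let $U$ be the set of vertices of colors 1 and 2. For each vertex of color 3, join its consecutive neighbors by auxiliary curves that run close to its edges. These curves can be drawn without any crossings, and together with the edges inside $U$ they connect $U$. Extend the forest induced by $U$ to a tree $S$ spanning $U$, using auxiliary curves.

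Let $J$ be the boundary of a thin neighborhood of $S$. It is a simple closed curve that separates $U$ from the vertices of color 3. An edge of $\Gamma$ with an end of color 3 crosses $J$ exactly once, and we mark the crossing point. Every other edge lies in $S$, and we mark a point of $J$ next to its midpoint. Order the edges as their marks appear on $J$.

Join each vertex $w$ to the marks of its edges by following these edges, turning off at the midpoint in the case of an edge of $S$. This gives a star that has the same rotation as $w$, lies on one side of $J$, and has its leaves on $J$. Property (1) follows. Two vertices of the same color are nonadjacent and are on the same side of $J$. Their stars are therefore disjoint and on the same side of $J$, which gives (2).
\end{proof}

\begin{lemma}\label{lem:complete}
If $\Gamma$ has a good coloring, then $G(\Gamma)$ has an embedding.
\end{lemma}
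\begin{proof}
Let $\chi$ be a good coloring, and place the edges of $\Gamma$ on a circle in the order of Lemma \ref{lem:order}. Call a vertex {\em forward} if its edges $e_1,\ldots,e_d$ appear clockwise on the circle, and {\em backward} otherwise. Let $B(w,e)$ be the sequence $A(w,e),x(w,e)$, followed by $A_{d+1}$ if $e$ is the last edge $e_d$ of $w$.

Replace each edge $e=(w,w')$ by an interval, its {\em group}. If $w$ is forward, the group is, in clockwise order,
\[
\begin{array}{ll}
q_3,\ q_2,\ q_1,\ B(w,e),\ B(w',e) & \text{if $w'$ is forward,}\\[2pt]
\overline{B(w',e)},\ q_3,\ q_2,\ q_1,\ B(w,e) & \text{if $w'$ is backward,}
\end{array}
\]
where the bar denotes reversal. If $w$ is backward, use the mirror image of the first sequence when $w'$ is backward, and of the second when $w'$ is forward.

The edges of $T_w$ and the edges from the nodes $A(w,e)$ to the nodes $q_i$ are said to {\em belong} to $w$. They get color $\chi(w)$. The four remaining edges of the group of $e$ are $(q_1,q_2)$, $(q_2,q_3)$, $(q_1,x(w,e))$ and $(q_3,x(w',e))$. They get the color different from $\chi(w)$ and $\chi(w')$.

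These four edges do not conflict with each other, and every other edge with an end in the group belongs to $w$ or $w'$. Edges that belong to different vertices of the same color do not conflict, by Lemma \ref{lem:order}(2). Finally, consider the edges that belong to one vertex $w$. The nodes of $T_w$ appear on the circle in boundary order, and the nodes $q_1,q_2,q_3$ of an edge $e$ lie between $A(w,e)$ and its predecessor on this boundary. So these edges do not conflict either.

We have embedded $G_0$ so that all edges at each $A(w,e)$ have one color and $x(w,e)$ is next to $A(w,e)$. Insert the copies of $Q$ one at a time by Lemma \ref{lem:insert}. Each insertion preserves these two conditions for all the other pairs $A(w,e),x(w,e)$.
\end{proof}

It remains to show that graphs with a good coloring are hard to tell from graphs with no 3-coloring at all. An instance of {\em planar 3-SAT} is a formula in conjunctive normal form, with at most three literals per clause, whose variable--clause incidence graph is planar. Satisfiability of such formulas is NP-complete \cite{L}.

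\begin{lemma}\label{lem:sat}
Given an instance $\varphi$ of planar 3-SAT with a connected incidence graph, one can construct in polynomial time a connected plane graph $\Gamma$ such that\\
(1) if $\Gamma$ is 3-colorable, then $\varphi$ is satisfiable, and\\
(2) if $\varphi$ is satisfiable, then $\Gamma$ has a good coloring.
\end{lemma}
\begin{proof}
Draw the incidence graph in the plane and put a {\em face vertex} in each face. Subdivide each incidence edge with a {\em junction}, and join the junction to the face vertices on its two sides. Join each clause with $k$ literals by $4-k$ parallel edges to the face vertex of one of its incident faces. This gives a connected plane multigraph $M$ in which all junctions and clauses have degree four. We obtain $\Gamma$ from $M$ in three steps.

{\em Wires.} Replace each edge of $M$ by a path, called a {\em wire}. A wire has three internal vertices if it joins a junction to a clause, or a variable to the junction of a positive occurrence. All other wires have two internal vertices. The variables, the face vertices and the internal vertices of the wires are called {\em Boolean}. The four neighbors of a junction or a clause are its {\em ports}.

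{\em Junctions and clauses.} The ports of a junction are, in cyclic order, $p,g,y,g'$, where $p$ is on the side of the clause and $y$ is on the side of the variable. Replace the junction by two adjacent vertices $h,h'$. Join $h$ to $p,g,g'$ and join $h'$ to $y,g,g'$. Replace a clause with ports $p_1,\ldots,p_4$, in cyclic order, by two triangles $k_1k_2k_5$ and $k_3k_4k_6$, the edge $(k_5,k_6)$, and the edges $(k_i,p_i)$ for $i=1,\ldots,4$.

{\em Reference vertices.} Put a vertex $r_f$ in each face $f$ of $M$, and choose a spanning tree of the dual of $M$. On each wire that is dual to a tree edge $(f,f')$, choose two adjacent internal vertices and join both of them to $r_f$ and $r_{f'}$. Join every other Boolean vertex to $r_f$ for just one of its incident faces $f$.

All three steps preserve planarity.

(1) Consider a proper 3-coloring. Two vertices that are both adjacent to the two ends of an edge have the same color. Hence all vertices $r_f$ have the same color, say 1. The Boolean vertices then have colors 2 and 3, alternating along the wires. For the same reason, the ports $g,g'$ of a junction have the same color. A port on a wire from a face vertex has the color of that vertex. Since the dual of the incidence graph is connected, all face vertices have the same color, say 3.

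Set a variable to true if it has color 2. By the lengths of the wires, the port $y$ of a junction has color 2 exactly when the corresponding literal is false, and the two ports on a wire from a junction to a clause have the same color.

If all four ports of a clause had color 3, then $k_5$ and $k_6$ would both have color 3. So some port has color 2, and it must lie on a wire from a junction. At this junction $p$ has color 2 and $g$ has color 3. Hence $h$ has color 1, $h'$ has color 2, and $y$ has color 3. The literal is true, so the clause is satisfied.

(2) Take a satisfying assignment and select one true literal in each clause. Give color 1 to the vertices $r_f$, color 2 to the true variables, and color 3 to the false variables and the face vertices. On a wire from a junction to a clause, give color 2 to both ports if the literal is selected, and color 3 otherwise. Extend the coloring along all wires by alternating 2 and 3.

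At a junction, $g$ and $g'$ have color 3, and at most one of $p,y$ has color 2. Give colors 1 and 2 to $h,h'$, so that the one adjacent to a port of color 2, if there is one, gets color 1. At a clause, exactly one port has color 2, and by symmetry we may assume that it is $p_1$. Give $k_1,\ldots,k_6$ the colors $3,1,1,2,2,3$. This coloring is proper.

The vertices $r_f$ and the Boolean vertices of color 2 induce a subdivision of the dual spanning tree with some leaves added. Each junction adds to this the edge $(h,h')$, joined to the rest by at most one edge. Each clause adds the two isolated edges $(k_2,k_5)$ and $(k_3,k_4)$. Thus the vertices of colors 1 and 2 induce a forest.
\end{proof}

We can now prove the two results announced in the introduction.

\begin{theorem}\label{thm:main}
It is NP-complete to decide whether a planar graph has a book embedding in three pages. This holds even for planar graphs of maximum degree at most $\Delta$ whose pagenumber is either three or four.
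\end{theorem}
\begin{proof}
An embedding can be checked in polynomial time, so the problem is in NP. Let $\varphi$ be an instance of planar 3-SAT. We may assume that its incidence graph is connected, since otherwise we treat the components separately and take the disjoint union of the resulting graphs.

Construct $\Gamma$ by Lemma \ref{lem:sat}, and then $G(\Gamma)$. As $Q$ is a fixed graph, this takes polynomial time. If $\varphi$ is satisfiable, then $G(\Gamma)$ has a 3-page embedding by Lemma \ref{lem:complete}. If $G(\Gamma)$ has a 3-page embedding, then $\varphi$ is satisfiable by Lemmas \ref{lem:sound} and \ref{lem:sat}.

The pagenumber of $G(\Gamma)$ is at most four by \cite{Ya1}. It is at least three because $G(\Gamma)$ contains $Z$, and a 2-page embedding of $Z$ would give a 3-page embedding of $Z+ab$.
\end{proof}

\begin{theorem}\label{thm:local}
For every $m$ there is a planar graph of maximum degree at most $\Delta$ that needs four pages, while all its subgraphs with at most $m$ nodes can be embedded in three pages.
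\end{theorem}
\begin{proof}
Let $\Gamma$ be a wheel whose rim has odd length greater than $m$. It is not 3-colorable, so $G(\Gamma)$ needs four pages by Lemma \ref{lem:sound}.

A subgraph with at most $m$ nodes misses all three nodes $q_1,q_2,q_3$ of some edge $e$ of $\Gamma$. Cut $e$ in the middle, turning it into two pendant edges, and call the new plane graph $\Gamma'$. With the edges at each vertex numbered as before, our subgraph is contained in $G(\Gamma')$.

In $\Gamma'$, give color 3 to the hub and, if $e$ is a spoke, also to the end of $e$ on the rim. The other vertices induce a forest, which we color with 1 and 2. This is a good coloring, so $G(\Gamma')$ has a 3-page embedding by Lemma \ref{lem:complete}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BRS} P. Bachmann, I. Rutter, P. Stumpf. On 3-coloring circle graphs. arXiv:2309.02258, 2023.

\bibitem{BKKPRU} M. A. Bekos, M. Kaufmann, F. Klute, S. Pupyrev, C. Raftopoulou, T. Ueckerdt. Four pages are indeed necessary for planar graphs. {\em J. Comput. Geom.} 11(1), 332--353, 2020.

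\bibitem{BK} F. Bernhart, P. C. Kainen. The book thickness of a graph. {\em J. Combin. Theory Ser. B} 27, 320--331, 1979.

\bibitem{BDFJP} M. Bonamy, K. K. Dabrowski, C. Feghali, M. Johnson, D. Paulusma. Recognizing graphs close to bipartite graphs with an application to colouring reconfiguration. arXiv:1707.09817, 2017.

\bibitem{BEL} S. A. Burr, P. Erd\H{o}s, L. Lov\'asz. On graphs of Ramsey type. {\em Ars Combin.} 1, 167--190, 1976.

\bibitem{CLR} F. R. K. Chung, F. T. Leighton, A. L. Rosenberg. Embedding graphs in books: a layout problem with applications to VLSI design. {\em SIAM J. Algebraic Discrete Methods} 8, 33--58, 1987.

\bibitem{DMP} F. Dross, M. Montassier, A. Pinlou. Partitioning a triangle-free planar graph into a forest and a forest of bounded degree. {\em European J. Combin.} 66, 81--94, 2017.

\bibitem{FMP} H. de Fraysseix, P. Ossona de Mendez, J. Pach. A left-first search algorithm for planar graphs. {\em Discrete Comput. Geom.} 13, 459--468, 1995.

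\bibitem{GMOPR} R. Ganian, H. M\"uller, S. Ordyniak, G. Paesani, M. Rychlicki. A tight subexponential-time algorithm for two-page book embedding. arXiv:2404.14087, 2024.

\bibitem{GJS} M. R. Garey, D. S. Johnson, L. Stockmeyer. Some simplified NP-complete graph problems. {\em Theoret. Comput. Sci.} 1, 237--267, 1976.

\bibitem{L} D. Lichtenstein. Planar formulae and their uses. {\em SIAM J. Comput.} 11, 329--343, 1982.

\bibitem{Oll} L. T. Ollmann. On the book thicknesses of various graphs. {\em Proc. 4th Southeastern Conference on Combinatorics, Graph Theory and Computing}, 459, 1973.

\bibitem{W} A. Wigderson. The complexity of the Hamiltonian circuit problem for maximal planar graphs. Technical Report 298, Princeton University, 1982.

\bibitem{Ya1} M. Yannakakis. Embedding planar graphs in four pages. {\em J. Comput. System Sci.} 38, 36--67, 1989.

\bibitem{Ya2} M. Yannakakis. Planar graphs that need four pages. {\em J. Combin. Theory Ser. B} 145, 241--263, 2020. arXiv:2005.14111.

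\end{thebibliography}

\end{document}
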